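# Brane quantization of compact symplectic manifolds: existence, uniqueness and independence of polarization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gukov and Witten predicted that a compact symplectic manifold $M$, embedded as a Lagrangian brane in a holomorphic symplectic variety $X$, determines a finite-dimensional module over the non-formal quantization of $X$, with no choice of polarization. We construct this module at every large level, provided the parameters of the quantization surject onto $H^2(M)$. If $b_1(M)=0$, it is invariant under isotopy of the brane. If $M$ is simply connected, it is unique and, when $M$ is a real locus, satisfies an exact Stone–von Neumann theorem. As an application, the curve operators of the $SU(2)$ TQFT are Berezin–Toeplitz operators on generic parabolic moduli spaces of every positive genus.

## 1. Introduction

### The problem

Gukov and Witten [GW] proposed to quantize $(M,\omega)$ by embedding it in a complexification $(X,\Omega)$. In the A-model of $(X,\operatorname{Im}\Omega)$, the manifold $M$ supports a Lagrangian brane $\mathcal B$, and $X$ supports a coisotropic brane $\mathcal B_{cc}$. The algebra $A=\operatorname{Hom}(\mathcal B_{cc},\mathcal B_{cc})$ should be a non-formal deformation of the ring of functions on $X$. The quantization of $M$ should be the $A$-module $\operatorname{Hom}(\mathcal B,\mathcal B_{cc})$.

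For compact $M$, this module should have dimension given by an index formula, need no polarization, be invariant under Hamiltonian isotopy, and be unitary when $M$ is a real locus [GW, GaW]. These predictions concern the representation theory of $A$, so they can be posed without defining the A-model. They are the subject of this paper.

### Previous results

The existing constructions use a polarization or a special geometry.

* For Kähler $M$, Chan–Leung–Li [CLL] and Yau [Y] realize the action by twisted differential operators on holomorphic sections.
* Bischoff–Gualtieri [BG] treat toric varieties. The papers [CLLSY, SY] treat torus fibres of SYZ fibrations.
* Leung–Yau–Ye [LYY] construct formal modules in the presence of a Lagrangian fibration.
* Gukov–Koroteev–Nawata–Pei–Saberi [GKNPS] match branes with modules case by case for the rank one double affine Hecke algebra.

On a general compact $M$, there are representations only modulo $O(\hbar^\infty)$ [BdMG, KM, F, MM]. Ioos–Kazhdan–Polterovich [IKP] corrected approximate representations to exact ones for compact Lie algebras and the quantum torus. They deduced uniqueness of quantization up to $O(\hbar)$ for $S^2$ and $T^2$, and raised the general classification problem.

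### Setting

Let $(X,\Omega)$ be a smooth affine symplectic variety of complex dimension $2n>0$. A *brane* is a closed connected smooth submanifold $M\subset X$ of real dimension $2n$ on which $\omega=\Omega|_M$ is real and nondegenerate. We assume that $M$ has a prequantum line bundle $L$, of curvature $-i\omega$. It need not admit any polarization.

Let $\Lambda$ be the ring of holomorphic functions of $(\hbar,t)$ on a ball about $0$ in $\mathbb C\times\mathbb C^m$, where $m\ge0$. Put $\mathfrak m=(\hbar,t)$. A *quantization* of $X$ is a finitely generated flat $\Lambda$-algebra $A$ such that $A/\hbar A$ is commutative, $A/\mathfrak mA=\mathbb C[X]$, and $[a,b]/i\hbar$ induces the Poisson bracket of $\Omega$. The Poisson algebra $A/\hbar A$ gives a formal deformation $\Omega_t$ of $\Omega$ (see §2), and hence a map
$$\kappa:\mathbb C^m\to H^2(M,\mathbb C),\qquad \kappa(v)=[\partial_v\Omega_t|_{t=0}]\big|_M .$$

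The *real case* is the case in which $A$ has an antilinear anti-involution $*$, extending the standard conjugation of $\Lambda$, and $M$ is a component of the resulting real locus of $X$.

The level $k$ ranges over an infinite set of positive integers. A sequence $t_k\in\mathbb C^m$ is *admissible* if it has an asymptotic expansion $t(1/k)$ for some *arc* $t(\hbar)\in\hbar\mathbb C[[\hbar]]^m$. We write $A_k$ for the fibre of $A$ at $(1/k,t_k)$.

Let $J$ be a compatible almost complex structure on $M$, and let $F$ be a Hermitian line bundle with connection. Let $H_k=H_k(J,F)$ be the kernel of the spin$^c$ Dirac operator twisted by $L^k\otimes F$. For large $k$,
$$\dim H_k=\int_M e^{k\omega/2\pi}\operatorname{ch}(F)\operatorname{Td}(M).$$
For $F=K_M^{1/2}$ this is the Gukov–Witten number $\int_Me^{k\omega/2\pi}\hat A(M)$. For Kähler $M$ and holomorphic $F$, we have $H_k=H^0(M,L^k\otimes F)$.

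Let $T_k(f)$ be multiplication by $f$ followed by projection to $H_k$. A *Toeplitz operator* with principal symbol $f_0$ is a sequence with an expansion $\sum_l k^{-l}T_k(f_l)$ in operator norm, where $f_l\in C^\infty(M)$.

**Definition.** A *brane module* for $M$ is a sequence of $A_k$-modules that, for some $(J,F)$ and large $k$, can be identified with $H_k(J,F)$ so that each $a\in A$ acts by a Toeplitz operator with principal symbol $a|_M$.

The relations of $A_k$ are required to hold exactly.

### Results

**Theorem A (existence).** *Suppose that $A$ is finitely presented and $\kappa$ is surjective. For every $(J,F)$ there is an admissible sequence $t_k$ such that $H_k(J,F)$ carries a brane module. For large $k$, its only endomorphisms are scalars. In the real case, the $t_k$ can be taken real and the modules can be taken to be irreducible $*$-representations.*

*If $\kappa$ is bijective and $b_1(M)=0$, then $(J,F)$ determines $t_k$ uniquely for large $k$.*

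The last statement is an exact Bohr–Sommerfeld condition: changing $t_k$ by $e^{-k}$ destroys the brane module.

If $b_2(M)=1$, for instance if $M$ is a surface, no hypothesis on $\kappa$ is needed. Indeed, substituting $\hbar(1+t)$ for $\hbar$ in a one-parameter quantization gives $\kappa(1)=-[\omega]$. So every finitely presented one-parameter quantization has brane modules at suitable values $\hbar=1/k+O(k^{-2})$.

**Theorem B (independence of choices).** *Fix a quantization $A$ and an admissible sequence $t_k$.*

1. *Suppose $M$ is simply connected. Then any two brane modules for $M$ are isomorphic for large $k$, whichever pairs $(J,F)$ define them. Moreover, a brane module can be realized with any prescribed $J$.*
2. *Suppose $b_1(M)=0$, and let $\iota_s:M\to X$, $s\in[0,1]$, be a smooth family of embeddings with $\iota_s^*\Omega=\omega$. Then every brane module for $\iota_0(M)$ is a brane module for $\iota_1(M)$.*

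By Moser's theorem, part 2 covers every isotopy through branes.

**Theorem C (Stone–von Neumann theorem).** *In the real case, let $M$ be simply connected and let $t_k$ be real and admissible. Let $\rho_k$ be unital $*$-representations of $A_k$ on nonzero Hilbert spaces of arbitrary dimension, such that*
$$\limsup_k\|\rho_k(a)\|\le\max_M|a|\qquad\text{for all }a\in A.\tag{1.1}$$
*Then for every $J$ there is an $F$ such that, for large $k$, $\rho_k$ is unitarily equivalent to a multiple of an irreducible $*$-representation $\pi_k$ on $H_k(J,F)$. The $\pi_k$ form a brane module.*

By Theorem B, $\pi_k$ is unique up to unitary equivalence. Thus $A$ and $M$ alone determine the quantum Hilbert space.

**Application.** In §9 we deduce that the skein-theoretic $SU(2)$ TQFT space of a surface of genus at least one, with generic boundary colours, is the geometric quantization of the moduli space, and that all curve operators are Toeplitz operators. Marché–Paul [MP] proved such a statement for the one-holed torus and the four-holed sphere. For general surfaces, Detcherry [D] obtained asymptotics over the interior of the moment polytope.

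**Scope.** We take the algebra $A$ as given and work at large level. We do not construct a category of coisotropic branes.

**Method.** We first show that, modulo $O(k^{-\infty})$, the self-Ext groups of the Toeplitz representation are the cohomology of $M$ (Theorem 4.1). This adapts von Neumann's Gaussian projector [vN]. It also classifies all asymptotic representations of a star product on a simply connected prequantized manifold (Theorem 4.2). The Ext computation gives polynomial lower bounds for the linearized relations of $A$, which allow us to remove errors of size $O(k^{-\infty})$. This last step is in the spirit of Weil's rigidity theorem and of Kazhdan's method as used in [IKP].

## 2. Star products

Star products are unital and bidifferential, with $f\star g-g\star f=i\hbar\{f,g\}+O(\hbar^2)$. An *equivalence* is an isomorphism $\mathrm{id}+\sum_{l\geq1}\hbar^lG_l$ whose coefficients are differential operators. We use the following published results.

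**(T) Toeplitz calculus [MM].** For a Hermitian vector bundle $F$ with connection and sections $f,g$ of $\operatorname{End}F$,
$$T_k(f)T_k(g)\sim\sum_l k^{-l}T_k(C_l(f,g)),$$
where the $C_l$ are bidifferential and $C_0(f,g)=fg$. Also $\|T_k(f)\|\to\max|f|$. For a line bundle, this defines a star product $\star_F$, which fixes our sign for the Poisson bracket. Complex conjugation is an anti-automorphism of $\star_F$, and
$$\operatorname{tr}T_k(f)=(k/2\pi)^n\int_M f\,\omega^n/n!+O(k^{n-1}).$$

**(S) Classification of star products (Deligne; see [GR]).** On a contractible open set, any two star products are equivalent. If $b_1=0$, every self-equivalence is conjugation by a star exponential. Every complex symplectic vector field is the leading term of a derivation.

Choose local equivalences $\star\to\star'$ on a good cover. They differ on overlaps by conjugation with star exponentials $u_{\alpha\beta}$, and
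$$u_{\alpha\beta}u_{\beta\gamma}u_{\gamma\alpha}=e^{c_{\alpha\beta\gamma}}$$
for a $\mathbb C[[\hbar]]$-valued cocycle $c$. The *relative class* $[c]\in H^2(M,\mathbb C)[[\hbar]]$ is additive, and vanishes exactly when the products are equivalent.

If the products agree through order $\hbar^l$, with $l\ge1$, the skew part of their difference at order $\hbar^{l+1}$ corresponds to a closed two-form $\beta$. In that case $[c]$ is a nonzero constant times $\hbar^{l-1}[\beta]$, plus $O(\hbar^l)$.

**(M) Morita equivalence [BW].** If $C^\infty(M,F)$ deforms to a bimodule over two star products, their relative class is $\pm2\pi i\,c_1(F)$. Applying (T) to $\mathbb C\oplus F$ shows that this is the relative class of $\star_F$ and $\star_{\mathbb C}$.

Now let $\hat A$ be the $\mathfrak m$-adic completion of $A$. Since $X$ is smooth and affine, its formal commutative deformations are trivial. Also, polydifferential cochains compute its Hochschild cohomology, by the Hochschild–Kostant–Rosenberg theorem. Hence
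$$\hat A\cong(\mathbb C[X][[\hbar,t]],\star_t),\qquad f\star_tg=fg+O(\hbar),$$
with bidifferential coefficients. The commutator at order $\hbar$ defines $\Omega_t$.

A brane is totally real. Indeed, if $v$ and $iv$ are tangent to $M$, then $\Omega(v,\cdot)|_M$ is both real and imaginary, so $v=0$. Restriction therefore identifies holomorphic jets on $X$ at points of $M$ with complex-valued jets on $M$. So algebraic polydifferential operators, and identities among them, restrict to $M$. Each arc $t(\hbar)$ thus gives homomorphisms
$$\varphi:A\longrightarrow\mathbb A=(\mathbb C[X][[\hbar]],\star)\longrightarrow\mathcal A=(C^\infty(M)[[\hbar]],\star),\qquad\star=\star_{t(\hbar)}.$$

**Lemma 2.1.** *Let $R,R'$ be commutative algebras, with $R$ finitely generated. Let $\psi=\sum\hbar^l\psi_l:R[[\hbar]]\to R'[[\hbar]]$ be multiplicative for two bidifferential deformations of the products. Then each $\psi_l$ is a differential operator along $\psi_0$.*

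*Proof.* Multiplicativity expresses $\psi_l(xg)-\psi_0(x)\psi_l(g)$ through $\psi_l(x)\psi_0(g)$, the $\psi_j$ with $j<l$, and the coefficients of the products. By induction it is a differential operator in $g$ for each of the finitely many generators $x$. Hence $\psi_l$ is a differential operator. ∎

In particular, the full symbol map of a brane module has the form $G\varphi$, where $G:\star\to\star_F$ is an equivalence.

**Lemma 2.2.** *(a) If $\kappa$ is bijective, there is a unique arc for which $\star$ is equivalent to $\star_F$. In the real case this arc is real.*

*(b) In the real case, suppose that the arc is real and $\star$ is equivalent to $\star_F$. Then the equivalence $G$ can be chosen so that $G\varphi(a^*)=\overline{G\varphi(a)}$.*

*Proof.* (a) Adding $\hbar^lv$ to the arc leaves $\star$ unchanged through order $\hbar^l$. At the next order, it changes the commutator by $i\partial_v\{\,,\}_t|_{t=0}$. By (S), the relative class changes by a nonzero constant times $\hbar^{l-1}\kappa(v)$, plus higher terms. So the coefficients of the arc can be chosen successively, and uniquely.

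In the real case, Lemma 2.1 extends $*$ to an antilinear anti-isomorphism between the products on $M$ for conjugate arcs. Thus the conjugate arc is also a solution, and uniqueness gives reality.

(b) Transport $*$ to $\star_F$ by any equivalence, and let $\tau$ denote complex conjugation. Then $\alpha=*\circ\tau$ is a self-equivalence with $\tau\alpha\tau=\alpha^{-1}$. So $\beta=\exp(\frac12\log\alpha)$ satisfies $\beta\tau\beta^{-1}=*$. Compose the equivalence with $\beta^{-1}$. ∎

## 3. A local Stone–von Neumann theorem

### Asymptotic representations

Put $\hbar=1/k$. A sequence of vectors in normed spaces $V_k$ is *moderate* if it is $O(k^C)$ for some $C$. It is *negligible* if it is $O(k^{-C})$ for all $C$. Let $[V]$ be the space of moderate sequences modulo negligible ones, and write $\equiv$ for equality in $[V]$. Asymptotic summation embeds $\mathbb C((\hbar))$ in the ring $[\mathbb C]$.

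In §§3–4, $\mathcal A$ is any star product algebra on $(M,\omega)$. An *asymptotic representation* on Hilbert spaces $\mathcal H_k$ is a unital homomorphism $T:\mathcal A\to[B(\mathcal H)]$ such that
$$T\Big(\sum_j\hbar^jf_j\Big)=\sum_{j,l}\hbar^{j+l}T^{(l)}(f_j),\qquad T(f)^*-T(\bar f)=O(\hbar),$$
where each $T^{(l)}$ is a continuous linear map from $C^\infty(M)$ to bounded sequences of operators. The basic example is $f\mapsto T_k(Gf)$ for an equivalence $G:\star\to\star_F$. We call it a *Toeplitz representation*.

By Banach–Steinhaus, the remainder at each order in $T(f)T(g)\equiv T(f\star g)$ is controlled by $C^r$ norms of $f$ and $g$. Consequently the identities below are uniform over compact smooth families, and can be integrated.

Let $T,T'$ represent $\star,\star'$, and put $E=[B(\mathcal H',\mathcal H)]$. The space $C^\infty(M\times M)$ is the completed projective tensor square of $C^\infty(M)$. So the same uniformity extends $(f\otimes g)B=T(f)BT'(g)$ to an action on $E$ of
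$$\mathcal S=(C^\infty(M\times M)[[\hbar]],\ \star\otimes\star'^{\,\mathrm{op}}).$$

Finite partitions of unity identify $\mathcal S$-modules with sheaves of $\mathcal S$-modules on $M\times M$. Concretely, $B$ vanishes on $U\times U'$ if $T(f)BT'(g)\equiv0$ for all $f\in C_c^\infty(U)$ and $g\in C_c^\infty(U')$. Thus elements of $E$ have germs and supports.

Suppose $\star$ and $\star'$ are identified over an open set $U$ by an equivalence. Over $U$, the bimodule $\mathcal A$ is then an $\mathcal S$-module supported on the diagonal. Define the sheaf of *local intertwiners* on $U$ by
$$\mathcal L(T',T)=\mathcal Hom_{\mathcal S}(\mathcal A,E).$$
Its sections are the local sections $B$ of $E$ with $T(f)B\equiv BT'(f)$ for all $f$. They are supported on the diagonal, so they can be composed.

**Proposition 3.1.** *Fix $p\in U$ and a Darboux chart at $p$ in which $\star$ is identified with the Moyal product. Each asymptotic representation $T$ has a sequence of Hilbert spaces $K_k$, its vacuum spaces, with the following properties.*

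1. *The sheaf $\mathcal L(T',T)$ is locally constant. Its stalk at $p$ is $[B(K',K)]$, compatibly with identities and composition.*
2. *$\mathcal Ext^j_{\mathcal S}(\mathcal A,E)=0$ for $j>0$.*
3. *For a Toeplitz representation, $\dim K_k=1$ for large $k$.*

*Proof.* Let $y\in\mathbb R^{2n}$ be the coordinates, with $p=0$. Choose the sign of the standard symplectic form $\sigma$ so that $\ell_z(y)=\sigma(z,y)$ satisfies $\frac i\hbar[\ell_z,f]=-\partial_zf$. Take $\delta$ small, and cut off $\ell_z$ outside the ball of radius $100\delta$.

Let $Y_z$ be a representative of $T(\ell_z)$, linear in $z$, and put
$$W(z)=\exp(iY_z/\hbar),\qquad\nu=(2\pi\hbar)^{-n}.$$
Since $Y_z^*-Y_z=O(\hbar)$, the $W(z)$ are uniformly bounded for bounded real $z$. All arguments of $W$ below have length at most $5\delta$. An identity holds *locally* if it holds after multiplication on either side by any $T(f)$ with $f$ supported in $|y|\le10\delta$. Primes denote the corresponding objects for $T'$.

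*Step 1: Weyl relations.* For $f$ supported in $|y|\le50\delta$, the $s$-derivative of $W(-sz)T(f(\cdot-sz))W(sz)$ is negligible. Hence
$$W(z)T(f)W(-z)\equiv T(f(\cdot-z)).\tag{3.1}$$
So $W(z)$ translates supports by $z$, and locally $W(z)Y_uW(-z)\equiv Y_u+\sigma(z,u)$. Duhamel's formula gives the first of the following local identities, and integrating it gives the second:
$$\partial_uW(z)\equiv\tfrac i\hbar\big(Y_u+\tfrac12\sigma(z,u)\big)W(z),\qquad W(u)W(z)\equiv e^{i\sigma(u,z)/2\hbar}W(u+z).\tag{3.2}$$

*Step 2: the vacuum.* Put
$$Q=\nu\int_{|w|\le\delta}e^{-|w|^2/4\hbar}W(w)\,dw .$$
Shrinking the domain to any fixed neighbourhood of $0$ changes $Q$ negligibly. So by (3.1), $Q$ is locally supported on the diagonal.

Multiply the first identity in (3.2) by the Gaussian and integrate by parts. This gives $Y_uQ\equiv0$ locally, for each complex vector $u$ with $u\cdot w=i\sigma(w,u)$ for all $w$. These vectors and their conjugates span $\mathbb C^{2n}$. If $u_j$ is a basis of them, $\sum_j\bar\ell_{u_j}\star\ell_{u_j}$ is therefore invertible away from $y=0$. Hence $T(f)Q\equiv0$ for $f$ supported in $0<|y|\le10\delta$. Symmetrically, $QT(f)\equiv0$.

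Let $\chi_0$ be a cutoff equal to $1$ near $0$ and supported in $|y|<\delta$. Then $P=T(\chi_0)QT(\chi_0)$ is supported at $(0,0)$ and agrees locally with $Q$. We have the Gaussian integral
$$\nu\int e^{-(|w|^2+|v-z-w|^2)/4\hbar}\,e^{i(\sigma(w,z+v)+\sigma(z,v))/2\hbar}\,dw=e^{-(|v|^2+|z|^2)/4\hbar}.$$
Together with (3.2), it gives
$$PW(z)P\equiv e^{-|z|^2/4\hbar}P\qquad(|z|\le\delta).\tag{3.3}$$
In particular $P^2\equiv P$. By holomorphic functional calculus, a negligible change makes $P$ an idempotent for large $k$. Let $K_k$ be its range. Then $PEP'=[B(K',K)]$.

*Step 3: resolution of the identity.* Put $P_z=W(z)PW(-z)$, which is supported at $(z,z)$. We claim that for $f$ supported in $|y|<\delta$,
$$\nu\int f(z)P_z\,dz\equiv T(e^{\hbar\Delta/4}f),\tag{3.4}$$
where the exponential is a formal series. Neither side changes on multiplication by $T(\chi)$, where $\chi=1$ near $\operatorname{supp}f$. By (3.2) and the substitution $w=\hbar\zeta$, the left side is then
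$$(2\pi)^{-2n}\int_{|\zeta|\le\delta/\hbar}\Big(\int f(z)e^{i\sigma(z,\zeta)}dz\Big)e^{-\hbar|\zeta|^2/4}\,e^{iY_\zeta}T(\chi)\,d\zeta .$$
By Duhamel's formula, $e^{iY_\zeta}T(\chi)$ agrees with the expansion of $T(e^{i\ell_\zeta}\star\chi)$ to any order $l$, with error $O(\hbar^l(1+|\zeta|)^{C_l})$. The inner integral is a Schwartz function of $\zeta$. Fourier inversion now gives (3.4).

For a Toeplitz representation, take traces in (3.4). By (T),
$$\nu\dim K_k\int f=\nu\Big(\int f+O(\hbar)\Big).$$
This proves part 3.

*Step 4: intertwiners.* Put
$$D_uB=\tfrac i\hbar(Y_uB-BY'_u),\qquad\tau_zB=W(z)BW'(-z).$$
Then $\frac d{ds}\tau_{sz}=\tau_{sz}D_z$. Let $e_j$ be the standard basis and write $D_j=D_{e_j}$.

Near $(0,0)$, the $2n$ elements $\ell_{e_j}\otimes1-1\otimes\ell_{e_j}$ of $\mathcal S$ commute. Their symbols are coordinates defining the diagonal. Their Koszul complex therefore resolves $\mathcal A$ modulo $\hbar$, and hence resolves $\mathcal A$, since all terms are $\hbar$-adically complete and torsion-free. So $\mathcal Ext^\bullet(\mathcal A,E)$ is the Koszul cohomology of $D_1,\dots,D_{2n}$. In particular, $\mathcal L$ is their joint kernel.

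If $B$ is an intertwiner over a small convex open set $V$, integration along segments gives
$$\tau_zB\equiv B\quad\text{over }V\cap(V+z).\tag{3.5}$$
So $B$ is determined by its germ at any point of $V$.

Represent a germ $B\in\mathcal L_p$ by an element supported on the diagonal near $0$. Integrating (3.5) against the Gaussian gives $PB\equiv BP'$. Hence the map
$$\mathcal L_p\to PEP',\qquad B\mapsto PBP'$$
respects identities and composition. Equation (3.5) also gives $P_zB\equiv\tau_z(PBP')$ for small $z$. With (3.4), this shows that the map is injective.

For surjectivity, take $b\in PEP'$. Choose $\chi$ supported in $|y|<\delta$ and equal to $1$ on $V=\{|y|<\delta/2\}$, and put
$$B=\nu\int\chi(z)\,\tau_zb\,dz .$$
By (3.2), $D_u\tau_zb\equiv\partial_u(\tau_zb)$, since the scalar terms cancel. Thus
$$D_uB\equiv-\nu\int(\partial_u\chi)(z)\,\tau_zb\,dz.$$
This vanishes over $V$, because $\tau_zb$ is supported at $(z,z)$. So $B$ is an intertwiner over $V$. By (3.3),
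$$PBP'\equiv\Big(\nu\int\chi(z)e^{-|z|^2/2\hbar}dz\Big)b\equiv b.$$

We have also shown that every germ at $p$ extends to the ball of radius $\delta/2$. The same radius works at nearby points, and extensions are unique by (3.5). So $\mathcal L$ is locally constant. This proves part 1.

*Step 5: the Poincaré lemma.* For part 2, it suffices to show that, on germs at $(0,0)$, each $D_j$ maps the joint kernel of $D_1,\dots,D_{j-1}$ onto itself.

Let $C$ lie in this kernel, and let $\epsilon>0$ be small. Choose a function $\theta$ that depends only on $y_j$ for $|y|\le\delta$, equals $1$ near $y_j=0$, and vanishes near $y_j=-\epsilon$. Put
$$B=-\int_0^\epsilon\tau_{se_j}(T(\theta)C)\,ds .$$
Then $D_jB=T(\theta)C-\tau_{\epsilon e_j}(T(\theta)C)$, whose germ at $(0,0)$ is $C$. For $l<j$, the operator $D_l$ commutes near the origin with $T(\theta)$ and, by Step 1, with $\tau_{se_j}$. So $D_lB$ vanishes near $(0,0)$. ∎

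## 4. Global consequences

**Theorem 4.1.** *For asymptotic representations $T,T'$ of $\mathcal A$,*
$$\operatorname{Ext}^j_{\mathcal S}(\mathcal A,E)\cong H^j(M,\mathcal L(T',T)).$$
*If $T=T'$ is a Toeplitz representation, this group is $H^j(M,[\mathbb C])$. Moreover,*
$$\operatorname{Ext}^j_{\mathcal S}(\mathcal A,\mathcal A[\hbar^{-1}])\cong H^j(M,\mathbb C((\hbar))),$$
*and $T:\mathcal A[\hbar^{-1}]\to E$ induces extension of scalars.*

*Proof.* The first statement follows from Proposition 3.1(2) and the local-to-global spectral sequence. For a Toeplitz representation, parts 1 and 3 show that $\mathcal L(T,T)$ is the constant sheaf $[\mathbb C]\cdot1$. On $\mathcal A[\hbar^{-1}]$ we have $D_u=-\partial_u$, so the Koszul complex is the de Rham complex. The last assertion follows by naturality. ∎

**Theorem 4.2.** *Let $M$ be simply connected, and let $T$ be an asymptotic representation of $\mathcal A$ on nonzero spaces. For every $J$ there are a line bundle $F$, a Toeplitz representation $T^F$ of $\mathcal A$ on $H_k(J,F)$, and isomorphisms $\Theta_k:H_k\otimes K_k\to\mathcal H_k$ for large $k$, such that $\Theta$ and $\Theta^{-1}$ are moderate and*
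$$\Theta^{-1}T(f)\Theta\equiv T^F(f)\otimes1.$$

*Proof.* First, $K_k\ne0$ for large $k$. Otherwise the locally constant sheaf $\mathcal L(T,T)$ would vanish along a subsequence, and the identity operator would be negligible.

Let $T^0$ be the Toeplitz representation of $\star_{\mathbb C}$. Choose equivalences $\star\to\star_{\mathbb C}$ on a good cover, with $u_{\alpha\beta}$ and $c$ as in (S). On each $U_\alpha$ we obtain a constant sheaf $\mathcal L_\alpha(T^0,T)$. Right multiplication by $T^0(u_{\alpha\beta})$ identifies $\mathcal L_\alpha$ with $\mathcal L_\beta$ on the overlap.

Identify all these fibres with the faithful $[\mathbb C]$-module $[K]$. The transition maps become automorphisms of $[K]$ whose triple products are $e^{c_{\alpha\beta\gamma}}$. They define a cocycle with values in the discrete group $\operatorname{Aut}([K])/[\mathbb C]^\times$. This cocycle is trivial because $\pi_1(M)=1$. After changing the identifications, the transition maps are therefore scalars. So $e^c$ is a coboundary with values in $[\mathbb C]^\times$.

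For every integral 2-cycle $Z$, it follows that $e^{\langle c,Z\rangle}=1$ in $\mathbb C[[\hbar]]\subset[\mathbb C]$. Thus $[c]\in2\pi iH^2(M,\mathbb Z)$. By (S) and (M), $\star$ is equivalent to $\star_F$ for some $F$. This defines $T^F$.

Now $T$ and $T^F\otimes1_K$ represent the same algebra and have the same vacuum spaces. Their sheaves of intertwiners, in both directions, are constant. So the identity of $K$ extends to global intertwiners in both directions. They are mutually inverse modulo negligible operators at $p$, and hence everywhere. ∎

## 5. The linearized relations

We return to $\varphi:A\to\mathcal A$. Write $A=\Lambda\langle x_1,\dots,x_N\rangle/I$. Choose $r_1,\dots,r_R\in I$ whose reductions generate the kernel $\bar I$ of $\mathbb C\langle x\rangle\to\mathbb C[X]$. If $A$ is finitely presented, take them to generate $I$. In the real case, take all $x_j$ and $r_a$ self-adjoint.

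There is a standard exact sequence of bimodules [CQ]
$$0\to\bar I/\bar I^2\to\mathbb C[X\times X]^N\to\mathbb C[X\times X]\to\mathbb C[X]\to0 .$$
The kernel of $\mathbb C[X\times X]^R\to\bar I/\bar I^2$ has finitely many generators, say $S$ of them. Lift each generator to a two-sided combination of the $\bar r_a$ lying in $\bar I^2$. After adding terms with coefficients in $\bar I\otimes\mathbb C\langle x\rangle$, this combination is zero.

Flatness gives $I\cap\mathfrak m\Lambda\langle x\rangle=\mathfrak mI$. So in the finitely presented case these identities lift to exact identities
$$\sum_a\mu^b_a\cdot r_a=0\quad\text{in }\Lambda\langle x\rangle,\qquad b=1,\dots,S,\tag{5.1}$$
with $\mu_a^b\in\Lambda\langle x\rangle\otimes_\Lambda\Lambda\langle x\rangle^{\mathrm{op}}$.

For an $\mathcal S$-module $E$, we obtain through $\varphi$ a complex
$$E\xrightarrow{d^0}E^N\xrightarrow{d^1}E^R\xrightarrow{d^2}E^S.\tag{5.2}$$
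Here $d^0B=([B,x_j])_j$, the map $d^1$ is the linearization of $r$ in $x$, and $d^2$ is given by $\mu$. We omit $d^2$ if $A$ is not finitely presented.

**Lemma 5.1.** *The complex (5.2) computes $\operatorname{Ext}^j_{\mathcal S}(\mathcal A,E)$ for $j\le1$, and also for $j=2$ if $A$ is finitely presented.*

*Proof.* The complex is $\operatorname{Hom}_{\mathcal S}(P_\bullet,E)$ for a complex $P_\bullet\to\mathcal A$ of finite free $\mathcal S$-modules. We must show that $P_\bullet$ is the beginning of a resolution. By completeness and torsion-freeness, it suffices to check this modulo $\hbar$.

Modulo $\hbar$, it is the pullback to $M\times M$ of the beginning of a free resolution of the diagonal of $X$. Off the diagonal, that resolution is locally contractible. Near the diagonal, it is homotopy equivalent to the Koszul complex of the functions $z_j-z_j'$, where the $z_j$ are étale coordinates.

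Since $M$ is totally real of dimension $2n$, we have $z-z'=g\,(y-y')$ near the diagonal of $M\times M$. Here $y$ is a system of real coordinates and $g$ is an invertible smooth matrix. So the pulled-back Koszul complex resolves $C^\infty_M$. Partitions of unity give exactness on global sections. ∎

**Lemma 5.2.** *Let $A$ be finitely presented and $\kappa$ bijective. Let $T$ be a Toeplitz representation of $\mathcal A$, and $E=[\operatorname{End}H]$. Then the elements $T\varphi(\partial r/\partial t_j)\in E^R$ are cocycles whose classes form a $[\mathbb C]$-basis of $\ker d^2/\operatorname{im}d^1$.*

*Proof.* Differentiating (5.1) in $t$ shows that they are cocycles. We have $m=b_2(M)$. So by Theorem 4.1, it suffices to show that the classes of $\varphi(\partial r/\partial t_j)$, with coefficients in $\mathcal A[\hbar^{-1}]$, are independent over $\mathbb C((\hbar))$.

Suppose that $\varphi(\partial_vr)+d^1y=0$, where $v\in\mathbb C[[\hbar]]^m$ and $v(0)\ne0$. Then $x\mapsto y$, $t\mapsto v$, $\hbar\mapsto0$ defines a derivation $A\to\hbar^{-q}\mathcal A$ over $\varphi$, for some $q\ge0$. It extends by continuity to $\hat A$. Let $D$ be its restriction to $\mathbb C[X]$, extended continuously and $\mathbb C[[\hbar]]$-linearly. On $M$ we have
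$$D(f\star g)+\partial_v(f\star_tg)|_{t=t(\hbar)}=Df\star g+f\star Dg.\tag{5.3}$$

The second term is $O(\hbar)$. So the coefficient $\xi$ of $\hbar^{-q}$ in $D$ is a complex vector field on $M$. If $q>0$, the skew part of (5.3) at order $\hbar^{1-q}$ says that $\xi$ is symplectic. By (S), $\xi$ is the leading term of a derivation of $\mathcal A$. Subtracting $\hbar^{-q}$ times that derivation preserves (5.3) and lowers $q$.

We may thus take $q=0$. The skew part of (5.3) at order $\hbar$ now says that $\partial_{v(0)}\Omega_t|_{t=0}$ restricts to $\pm\mathcal L_\xi\omega$, which is exact. So $\kappa(v(0))=0$, a contradiction. ∎

The next lemma turns exactness into an estimate. We apply it to matrices with the Hilbert–Schmidt norm. On $\operatorname{End}H_k$ this norm differs from the operator norm by at most a power of $k$.

**Lemma 5.3.** *Let $U_k\xrightarrow{a}V_k\xrightarrow{b}W_k$ be moderate maps of finite-dimensional Hilbert spaces such that $[U]\to[V]\to[W]$ is exact. Then for some $C$ and all large $k$,*
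$$\|a^*v\|+\|bv\|\ge k^{-C}\|v\|\qquad(v\in V_k).$$

*Proof.* Otherwise there are unit vectors $v_k$, along a subsequence, with $a^*v$ and $bv$ negligible. Extend $v$ by zero. Exactness gives $v\equiv au$ with $u$ moderate. Then $\|v\|^2\equiv\langle u,a^*v\rangle\equiv0$, a contradiction. ∎

## 6. Existence

We prove Theorem A, leaving the uniqueness of $t_k$ to §7.

Restrict $t$ to a coordinate subspace on which $\kappa$ is bijective. Lemma 2.2 gives an arc and a Toeplitz representation $T$ of $\mathcal A$ on $H_k(J,F)$. Choose representatives
$$u_0=(\hat x,\hat t)\in(\operatorname{End}H_k)^N\times\mathbb C^m$$
of $(T\varphi(x),t(\hbar))$. Evaluating the relations at $\hbar=1/k$ gives a holomorphic map $u\mapsto r(u)\in(\operatorname{End}H_k)^R$. Since $T\varphi$ is a homomorphism, $r(u_0)$ is negligible. By (5.1), $\mu(u)r(u)=0$ for all $u$.

Lemmas 5.2 and 5.3 give
$$\|dr(u)^*v\|+\|\mu(u)v\|\ge k^{-C}\|v\|$$
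at $u=u_0$. Near $u_0$, the Lipschitz constants of $dr$ and $\mu$ are moderate. After increasing $C$, the inequality therefore holds on a ball $\|u-u_0\|\le k^{-C'}$. Taking $v=r(u)$, we obtain on this ball
$$\|dr(u)^*r(u)\|\ge k^{-C}\|r(u)\|.\tag{6.1}$$

Follow the gradient flow $\dot u=-dr(u)^*r(u)$ from $u_0$. While $u$ stays in the ball and $r(u)\ne0$, (6.1) gives
$$-\frac d{ds}\|r(u)\|=\frac{\|\dot u\|^2}{\|r(u)\|}\ge k^{-C}\|\dot u\|\ge k^{-2C}\|r(u)\|.$$
So the trajectory has length at most $k^C\|r(u_0)\|$, which is negligible. For large $k$, it never leaves the ball, and it converges to an exact zero $(\rho(x),t_k)\equiv u_0$ of $r$.

This zero is a representation $\rho$ of $A_k$ with $\rho(a)\equiv T\varphi(a)$ for all $a\in A$. It is therefore a brane module.

By Theorem 4.1, $\ker d^0=[\mathbb C]\cdot1$. Lemma 5.3 then shows that, for large $k$, no nonzero traceless matrix commutes with all $\rho(x_j)$. So the endomorphisms are scalars.

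In the real case, Lemma 2.2 lets us take $\hat x$ self-adjoint and $\hat t$ real. The function $\|r\|^2$ is invariant under the isometry $(x,t)\mapsto(x^*,\bar t)$. Its gradient flow preserves the fixed locus, so $t_k$ is real and $\rho$ is a $*$-representation. It is irreducible because its commutant is scalar. ∎

## 7. Rigidity

Assume $b_1(M)=0$. Fix an admissible sequence $t_k$, a Toeplitz representation $T$ of $\mathcal A$, and a representative $\hat x$ of $T\varphi(x)$. Relations are evaluated at $(1/k,t_k)$. By Theorem 4.1 and Lemmas 5.1 and 5.3, for some $C_1$,
$$\|d^0\xi\|\ge k^{-C_1}\|\xi\|\quad(\operatorname{tr}\xi=0),\qquad\|d^{0*}y\|+\|d^1y\|\ge k^{-C_1}\|y\|.\tag{7.1}$$

**Lemma 7.1.** *There is a constant $C$ with the following property for large $k$. Let $K\neq0$ be a Hilbert space, and let $Y\in B(H_k\otimes K)^N$ satisfy $r(Y)=0$ and $\|Y-\hat x\otimes1\|\le k^{-C}$. Then $Y$ is conjugate to $Z\otimes1$, where $Z\in(\operatorname{End}H_k)^N$ is independent of $Y$ and $K$, and*
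$$\|Z-\hat x\|\le k^C\|r(\hat x)\|.$$
*If $\hat x$ and $Y$ are self-adjoint, the conjugation can be taken unitary.*

*Proof.* By (7.1), $p=(d^{0*}d^0)^{-1}d^{0*}$ is a moderate left inverse of $d^0$ on $\mathfrak{sl}(H_k)$, and $(p,d^1)$ has a moderate left inverse. Expanding in matrix units shows that both left inverses remain moderate after tensoring with $B(K)$, uniformly in $K$. Let $k^{C_0}$ bound their norms, and take $C=2C_0+1$. We write $\hat x$ for $\hat x\otimes1$.

On $\mathfrak{sl}(H_k)\otimes B(K)$, consider the map
$$\xi\longmapsto\xi-p(e^\xi Ye^{-\xi}-\hat x).$$
It moves $0$ by at most $k^{C_0-C}$. Its derivative is $O(k^{C_0}(\|\xi\|+k^{-C}))$. So it is a contraction of the ball of radius $2k^{C_0-C}$. At the fixed point, $y=e^\xi Ye^{-\xi}-\hat x$ satisfies
$$py=0,\qquad r(\hat x+y)=0,\qquad\|y\|=O(k^{-C_0-1}).\tag{7.2}$$

Taylor's formula gives $d^1y=-r(\hat x)+O(\|y\|^2)$. Hence $\|y\|\le2k^{C_0}\|r(\hat x)\|$. If $y'$ is another solution of (7.2), then
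$$\|y-y'\|\le k^{C_0}\,O(\|y\|+\|y'\|)\,\|y-y'\|,$$
so $y'=y$.

Conjugation by unitaries of $K$ preserves (7.2), and therefore fixes $y$. Thus $\hat x+y=Z\otimes1$. Uniqueness for $K=\mathbb C$ shows that $Z$ is independent of $Y$ and $K$.

In the self-adjoint case, $p(y^*)=-(py)^*$. So the contraction preserves skew-adjoint $\xi$, and $e^\xi$ is unitary. ∎

**Uniqueness of $t_k$ in Theorem A.** Take two brane modules on $H_k(J,F)$. By Lemma 2.2, their parameters have the same arc. By (S), their symbol maps differ by an inner automorphism. After conjugation by a Toeplitz operator, they are negligibly close.

Now repeat the proof of Lemma 7.1 with $K=\mathbb C$ and with $t$ as an additional unknown. By Lemma 5.2 and $b_1(M)=0$, the sequence
$$E\to E^N\oplus[\mathbb C]^m\to E^R$$
is exact. So $(y,v)\mapsto(py,\ d^1y+\partial_vr)$ has a moderate left inverse. The uniqueness argument for (7.2) then shows that the two parameters coincide. ∎

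**Proof of Theorem B(1).** Two brane modules agree, modulo negligible operators, with $T\varphi$ and $T'\varphi$ for Toeplitz representations $T,T'$ of the same algebra $\mathcal A$. Their vacuum spaces are lines. As in the last paragraph of the proof of Theorem 4.2, an isomorphism between these lines extends to a moderate intertwiner with moderate inverse. After conjugating by it, the two exact modules are negligibly close. By Lemma 7.1, they are isomorphic.

For a prescribed $J$, apply Theorem 4.2 to $T$. Since $\dim K_k=1$, the map $\Theta$ realizes the module on some $H_k(J,F)$. ∎

**Proof of Theorem B(2).** Let $\star_s$ be the restriction of $\star$ along $\iota_s$, and let $\mathcal A$ be the algebra for $s=0$. By total reality, $\partial_s\iota_s^*=\xi_s\iota_s^*$ on $\mathbb C[X]$, for a complex vector field $\xi_s$ on $M$. Differentiating multiplicativity gives
$$\xi_s(f\star_sg)=\xi_sf\star_sg+f\star_s\xi_sg+f(\partial_s\star_s)g.\tag{7.3}$$

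Since $\omega$ is fixed, $\xi_s$ is symplectic, so $\xi_s=\{h_s,\cdot\}$ for a smooth family $h_s$. The operator $\eta_s=\xi_s-(i\hbar)^{-1}[h_s,\cdot]_{\star_s}$ is $O(\hbar)$ and also satisfies (7.3). Solve $\partial_sG_s=\eta_sG_s$ with $G_0=\mathrm{id}$, order by order. By (7.3), $G_s$ is an equivalence $\star_0\to\star_s$. Thus
$$\varphi_s=G_s^{-1}\iota_s^*:A\to\mathcal A$$
is a smooth family of homomorphisms with leading terms $\iota_s^*$.

Let the given brane module agree with $T\varphi_0$ modulo negligible operators. Choose representatives $\hat x(s)$ of $T\varphi_s(x)$ that are uniformly Lipschitz in $s$, with $r(\hat x(s))$ uniformly negligible.

We claim that (7.1) holds uniformly in $s$. Let $\mathcal S_I$ and $\mathcal A_I$ consist of smooth families over $[0,1]$ in $\mathcal S$ and $\mathcal A$. The proof of Lemma 5.1 applies with the parameter $s$. So both the family $\varphi_s$ and the constant family $\varphi_0$ give beginnings of free resolutions of $\mathcal A_I$ over $\mathcal S_I$.

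For any sequence $s_k$, evaluation at $s_k$ makes $[\operatorname{End}H]$ an $\mathcal S_I$-module. Both resolutions compute $\operatorname{Ext}^0$ and $\operatorname{Ext}^1$ from $\mathcal A_I$ to this module. Hence the complex at $\hat x(s_k)$ has $H^0=[\mathbb C]\cdot1$ and $H^1=0$. Apply Lemma 5.3 to sequences $s_k$ at which the constants in (7.1) are worst. This proves the claim.

The constants in Lemma 7.1 are therefore uniform in $s$. Move from $s=0$ to $s=1$ in steps of size at most $k^{-C-1}$. At each step, the lemma conjugates the module to within $k^C\sup_s\|r(\hat x(s))\|$ of $\hat x(s)$. This bound is negligible and does not accumulate, so the next step is possible. At $s=1$ we obtain a brane module for $\iota_1(M)$. ∎

## 8. Proof of Theorem C

We must first extend $\rho$ from polynomials to smooth functions. The self-adjoint generators embed $M$ in $\mathbb R^N$ as a component of $X\cap\mathbb R^N$.

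**Lemma 8.1.** *Under (1.1), there is an asymptotic representation $T$ of $\mathcal A$ with $T\varphi(a)\equiv\rho(a)$ for all $a\in A$.*

*Proof.* We use the ordered functional calculus of Feynman and Maslov (see [KM]). The operators $X_j=\rho(x_j)$ are self-adjoint and uniformly bounded. For a word $w=(j_1,\dots,j_q)$, the map
$$f_1\otimes\dots\otimes f_q\longmapsto f_1(X_{j_1})\cdots f_q(X_{j_q})$$
extends continuously to $C^\infty(\mathbb R^q)$, uniformly in $k$. Denote the extension by $\Phi\mapsto\Phi(X_w)$. For $w=(1,\dots,N)$, denote it by $\operatorname{Op}$.

*Products.* The commutator $[f(X_j),Y]$ is the divided difference $(f(a)-f(b))/(a-b)$, evaluated with one copy of $X_j$ on each side of $[X_j,Y]$. This is clear for polynomials and follows in general by continuity. Also, $[x_j,x_l]$ is $\hbar$ times an element of $A$.

Apply the divided difference formula twice. Interchanging adjacent letters then changes $\Phi(X_w)$ by $\hbar$ times a finite $\Lambda$-linear combination of expressions of the same kind. Their symbols are polynomial multiples of divided differences of $\Phi$. Adjacent equal letters merge by restriction to the diagonal, where divided differences become derivatives. Iterating gives
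$$\operatorname{Op}(f)\operatorname{Op}(g)\equiv\operatorname{Op}(f\circ g),\qquad\operatorname{Op}(f)^*=\operatorname{Op}(\bar f)+O(\hbar),$$
where $f\circ g=fg+\sum_{l\ge1}\hbar^lB_l(f,g)$, and the $B_l$ are bidifferential with polynomial coefficients.

Let $\psi:\mathbb C[x][[\hbar]]\to\mathbb A$ send monomials to ordered products of the generators. For polynomials, the rearrangements above are identities in $\mathbb A$. So $\psi(f\circ g)=\psi(f)\star\psi(g)$. By Lemma 2.1, whose proof does not use associativity, $\psi$ induces a multiplicative map
$$\psi:C^\infty(\mathbb R^N)[[\hbar]]\to\mathcal A$$
with differential coefficients. Its leading term is restriction to $M$.

*The kernel.* We show that $\operatorname{Op}$ is negligible on $\ker\psi$. Since $\rho(\mathfrak m^lA)=O(\hbar^l)$, asymptotic summation extends $\rho$ to $\mathbb A$. On $\mathbb C[x][[\hbar]]$ we have $\operatorname{Op}\equiv\rho\psi$. Lift generators of the ideal of $X$ to elements $q_1,\dots,q_d\in\mathbb C[x][[\hbar]]$ with $\psi(q_j)=0$ in $\mathbb A$. Then $\operatorname{Op}(q_j)\equiv0$.

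Let $q_0$ be a smooth function that vanishes near $M$ and equals $1$ outside a small neighbourhood of $M$. Choose $g$ vanishing near $M$ and equal to $1$ near $\operatorname{supp}q_0$. Modulo sequences tending to zero, the $X_j$ commute. By (1.1) and Weierstrass approximation, their joint spectrum lies in $M$. Hence $\|\operatorname{Op}(g)\|\to0$. By locality,
$$\operatorname{Op}(q_0)\operatorname{Op}(g)\equiv\operatorname{Op}(q_0\circ1)\equiv\operatorname{Op}(q_0).$$
It follows that $\operatorname{Op}(q_0)\equiv0$.

The leading terms of $q_0,\dots,q_d$ generate the ideal of $M$ in $C^\infty(\mathbb R^N)$. So any $f\in\ker\psi$ can be written $\sum_jg_j\circ q_j+\hbar f'$ with $f'\in\ker\psi$. Then $\operatorname{Op}(f)\equiv\hbar\operatorname{Op}(f')$. Iteration gives $\operatorname{Op}(f)\equiv0$.

*The representation.* Choose a real continuous linear extension operator $\eta:C^\infty(M)\to C^\infty(\mathbb R^N)$, and put
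$$T=\operatorname{Op}\,\eta\,(\psi\eta)^{-1}.$$
Then $T\psi\equiv\operatorname{Op}$. So $T$ is multiplicative, has the required form, and satisfies $T\varphi(x_j)\equiv X_j$. ∎

We now prove Theorem C. Apply Theorem 4.2 to $T$. Its proof allows any equivalence $\star\to\star_F$, and we choose one as in Lemma 2.2(b). Then $T^F\varphi(x)$ has a self-adjoint representative $\hat x$, and
$$\rho(x_j)\Theta\equiv\Theta(\hat x_j\otimes1).$$

Taking adjoints shows that $\Theta^*\Theta$ commutes with $\hat x_j\otimes1$ modulo negligible operators. Its spectrum lies in $[k^{-C},k^C]$ for some $C$. By Cauchy's formula, $(\Theta^*\Theta)^{-1/2}$ also commutes with $\hat x_j\otimes1$ modulo negligible operators. We may therefore replace $\Theta$ by its unitary part.

Lemma 7.1 now shows that $\rho(x)$ is exactly unitarily equivalent to $Z\otimes1$, with $Z\equiv\hat x$. The tuple $Z$ defines a $*$-representation $\pi_k$ of $A_k$, which is a brane module. It is irreducible by the first estimate in (7.1). ∎

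## 9. Curve operators in TQFT

Let $\Sigma$ be a compact connected oriented surface of genus at least one, with $b\ge1$ boundary circles. Fix an integer $D$ and even integers $0<n_1,\dots,n_b<D$ such that no sum $\sum\pm n_j$ lies in $2D\mathbb Z$. Let $X$ be the $SL_2(\mathbb C)$ character variety with boundary traces $2\cos(\pi n_j/D)$, and let $M$ be its $SU(2)$ locus.

There are no reducible characters, so $X$ is smooth and symplectic, and $M$ is open and closed in its real locus. By [MS], $M$ is a moduli space of stable parabolic bundles with fixed determinant. It is smooth, projective and unirational, hence simply connected.

Let $A$ be the Kauffman bracket skein algebra of $\Sigma$ with variable $-e^{i\pi\hbar/2D}$, with the $j$-th boundary curve set equal to $-2\cos(\pi(n_j+\hbar)/D)$. It is free over $\Lambda$ on the multicurves with no trivial or peripheral components, and it is finitely generated [Bu]. By [BFK, PS], it quantizes $X$ with a multiple $\Omega$ of Goldman's form, and a simple closed curve $\gamma$ reduces to $-\operatorname{tr}_\gamma$. Reflection in $\Sigma\times[0,1]$ gives an involution fixing the multicurves.

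Since the weights are rational, so is $[\omega]/2\pi$. After multiplying $D$ and the $n_j$ by a common factor, we may assume that $M$ has a prequantum bundle $L$.

Let $V_k$ be the Hilbert space assigned to $\Sigma$ by the $SU(2)$ TQFT [BHMV] at the root of unity $-e^{i\pi/2Dk}$, with boundary colours $kn_j$. For large $k$, it is a nonzero $*$-representation of $A_k$. Simple closed curves act with norm at most $2$. The curves of a pants decomposition have simple joint spectrum (see [BHMV, MP]).

**Corollary 9.1.** *There are a holomorphic line bundle $F$ on $M$ and, for large $k$, unitary isomorphisms*
$$V_k\cong H^0(M,L^k\otimes F)$$
*under which the operator of every simple closed curve $\gamma$ is a Toeplitz operator on all of $M$, with principal symbol $-\operatorname{tr}_\gamma$.*

*Proof.* We check (1.1). Modulo sequences tending to zero, the curve operators generate a commutative $C^*$-algebra. Its spectrum consists of real characters with $|\operatorname{tr}_\gamma|\le2$ for all simple closed $\gamma$. We must show that such a character lies in $M$.

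An irreducible real character comes from $SU(2)$ or $SL_2(\mathbb R)$. Suppose it comes from a representation $h$ into $SL_2(\mathbb R)$. Nonseparating simple loops generate $\pi_1\Sigma$, so one of them, $\alpha$, has noncentral image. Let $\beta$ be a simple loop crossing $\alpha$ once, at the base point. Then $\alpha$, $\beta$ and their commutator are all freely homotopic to simple closed curves.

Up to conjugation and sign, $h(\alpha)$ is either a rotation by an angle $\theta$ or a standard upper triangular unipotent matrix. In these two cases, respectively,
$$\operatorname{tr}[h(\alpha),h(\beta)]=2+\sin^2\theta\,\big(\|h(\beta)\|_{HS}^2-2\big)\qquad\text{or}\qquad2+h(\beta)_{21}^2.$$
The trace bounds for the commutator and for $\beta$ force $h(\beta)$ to commute with $h(\alpha)$. The loops $\beta$, together with $\alpha$, generate $\pi_1\Sigma$. So the image of $h$ lies in the centralizer of $h(\alpha)$, which is abelian. This contradicts irreducibility, and proves (1.1).

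Theorem C now gives $V_k\cong H_k\otimes K_k$, with $A_k$ acting on the first factor by Toeplitz operators. The pants curves have simple joint spectrum, so $\dim K_k=1$. Finally, only $c_1(F)$ was prescribed in Theorem 4.2, and $h^{2,0}(M)=0$. So we may take $F$ holomorphic with its Chern connection, and then $H_k=H^0(M,L^k\otimes F)$. ∎
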